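\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\G{{\mathcal G}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\newcommand{\jb}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}
\title[Landau damping without smallness]
{Stability of large Landau damped solutions and of their splitting approximations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Landau damped solutions of arbitrary size to the Vlasov--Poisson system on the torus, in any dimension and in Gevrey classes of index $\gamma>1/3$. If the weak limit of such a solution satisfies the Penrose condition, then all nearby data are damped too, with Lipschitz dependence uniformly in time. If the weak limit has a growing mode, the solution is unstable. In the stable case, damping can be detected at a single finite time, and splitting methods converge uniformly in time. The proof measures regularity through a vectorfield commuting with the free flow, so that time decay replaces smallness. The echoes carried by the time grid are controlled by counting lattice points near a hyperbola.
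\end{abstract}
\maketitle

\section{Introduction}

We study the large time behavior of solutions of arbitrary size to the Vlasov--Poisson system
\begin{equation}\label{eq:VP}
\partial_tf+v\cdot\nabla_xf+E[f]\cdot\nabla_vf=0,\quad (x,v)\in\T^d\times\R^d,\quad f_{\mid t=0}=f_0,
\end{equation}
where $d\ge1$ and $\T=\R/2\pi\Z$. The Fourier coefficients of the field are $\widehat E(0)=0$ and $\widehat E(k)=-i\kappa k|k|^{-2}\widehat f(k,0)$, where
\[
\widehat u(k,\eta)=(2\pi)^{-d}\iint u(x,v)e^{-ik\cdot x-i\eta\cdot v}dxdv.
\]
Here $\kappa=1$ for plasmas and $\kappa=-1$ for gravitation. The free flow $S(t)u=u(x-tv,v)$ is associated to the vectorfield
\[
J(t)=\nabla_v+t\nabla_x=S(t)\nabla_vS(-t).
\]
Regularity of $f$ with respect to $(\nabla_x,J)$ is thus ordinary regularity of the \emph{profile} $g(t)=S(-t)f(t)$. It implies decay, since $\widehat f(t,k,0)=\widehat g(t,k,kt)$.

Throughout, we fix $\gamma\in(1/3,1)$ and an integer $m>1+d/2$. For $\xi=(k,\eta)$, set
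\[
A_\lambda(\xi)=\jb\xi e^{\lambda\jb\xi^\gamma},\qquad
\|u\|_{\lambda,m}^2=\sum_{|\beta|\le m}\sum_{k\in\Z^d}\int_{\R^d}A_\lambda(\xi)^2|\partial_\eta^\beta\widehat u(\xi)|^2d\eta .
\]
We denote by $\G_{\lambda,m}$ the corresponding space of real functions, and we drop the index $m$ when it has the value fixed above. The weighted Sobolev norm $|u|_N$ is obtained by replacing $A_\lambda$ with $\jb\xi^N$. By a solution we mean one which is continuous in time for every norm $|\cdot|_N$. Such solutions are unique.

\begin{definition}\label{def:damped}
Let $f_0\in\G_{\lambda_0}$, $\lambda_0>0$. The solution to \eqref{eq:VP} is \emph{damped} if it is global and $|\widehat E(t,k)|\le Ce^{-\lambda\jb{k,kt}^\gamma}$ for some $C,\lambda>0$ and all $t\ge0$, $k\ne0$.
\end{definition}

The profile of a damped solution has a limit $g_\infty$ (Lemma~\ref{lem:damped}). Hence $f(t)$ converges weakly to $\mu_\infty=\Pi g_\infty$, where $\Pi$ is the average in $x$. For $\mu=\mu(v)$, write $\widehat\mu(\eta)=\widehat\mu(0,\eta)$ and
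\[
D_k(z)=1+\kappa\int_0^\infty t\,\widehat\mu(kt)e^{-zt}dt,\qquad
P(\mu)=\inf_{k\ne0,\ \operatorname{Re}z\ge0}|D_k(z)| .
\]
The Penrose condition \cite{Pen} reads $P(\mu)>0$.

Mouhot and Villani \cite{MV} proved that small analytic perturbations of an equilibrium satisfying this condition are damped. The range $\gamma>1/3$ was obtained in \cite{BMM}, with a shorter proof in \cite{GNR}, and the endpoint $\gamma=1/3$ in \cite{IPWW}. Plasma echoes are the obstruction to lower regularity \cite{Bed,Luo}. All these results concern a small neighborhood of a homogeneous state. Damped solutions can also be constructed backward from $t=\infty$ \cite{CM,HV,BCGIR,IPWW}, in some cases without smallness, but this does not tell whether large damped solutions survive a perturbation of their Cauchy data. The large distributions of \cite{WXX} concern a different model, with two species and a screened interaction. To our knowledge, the stability of a general damped solution to \eqref{eq:VP} has remained open.

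The same question arises for time discretizations. Let $N(t)u=u(x,v-tE[u](x))$ be the flow of $\partial_tf+E[f]\cdot\nabla_vf=0$. For $\tau\in(0,1]$ and $\alpha\in[0,1]$, consider
\begin{equation}\label{eq:scheme}
Z^{n+1}=S((1-\alpha)\tau)N(\tau)S(\alpha\tau)Z^n .
\end{equation}
The values $\alpha=0,1$ give the Lie--Trotter methods, and $\alpha=1/2$ gives the Strang method of Cheng and Knorr \cite{CK}. Convergence on bounded time intervals is proved in \cite{EO,CCFM}. Faou, Horsin and Rousset \cite{FHR} obtained uniform in time estimates for small solutions to the Vlasov-HMF model, whose field has only two Fourier modes.

Our strategy comes from the work of Carles and Su \cite{CS} on nonlinear Schr\"odinger equations (see \cite{Bal} for linear equations with a potential). They propagate the vectorfield $x+it\nabla$ through the splitting scheme. The resulting decay makes the nonlinear terms small near $t=\infty$, however large the solution is, and the scheme can then be compared with any scattering solution for all time. We apply this idea with the kinetic vectorfield $J$. We prove a stability estimate for the scheme, uniform in $\tau$, and then let $\tau\to0$.

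\begin{theorem}\label{theo:stab}
Let $f_0\in\G_{\lambda_0}$. Suppose that the solution $f$ is damped and that $P(\mu_\infty)>0$. There exist $\lambda_1,\eps_1,C>0$ such that if $\|f_0'-f_0\|_{\lambda_0}\le\eps_1$, then the solution $f'$ with datum $f_0'$ is global, and
\[
\sup_{t\ge0}\|S(-t)(f'(t)-f(t))\|_{\lambda_1}\le C\|f'_0-f_0\|_{\lambda_0}.
\]
Moreover, $f'$ is damped and its weak limit satisfies the Penrose condition. In particular, the data with these two properties form an open subset of $\G_{\lambda_0}$.
\end{theorem}

The assumption on the limit is sharp, up to zeros of $D_k$ on the imaginary axis.

\begin{theorem}\label{theo:instab}
Let $f_0\in\G_{\lambda_0}$, and suppose that $f$ is damped. Suppose that for $\mu=\mu_\infty$, we have $D_{k_0}(z_0)=0$ for some $k_0\neq0$ and $\operatorname{Re}z_0>0$. There exist $\delta_0>0$ and $\varphi\in\G_{\lambda_0}$ such that for all sufficiently small $\eps>0$, no global solution $f^\eps$ with datum $f_0+\eps\varphi$ satisfies
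\[
\sup_{t\ge0}|S(-t)(f^\eps(t)-f(t))|_{d+3}\le\delta_0 .
\]
\end{theorem}

The hypothesis of Theorem~\ref{theo:stab} can be checked at a single time.

\begin{theorem}\label{theo:crit}
Given $\lambda_0,M,P_0>0$, there exist $T_*,\lambda_1,c,C>0$ with the following property. If $T\ge T_*$, $\|F\|_{\lambda_0}\le M$ and $P(\Pi F)\ge P_0$, then the solution such that $f(T)=S(T)F$ exists on $[T,\infty)$, and
\[
\sup_{t\ge T}\|S(-t)f(t)-F\|_{\lambda_1}\le Ce^{-cT^\gamma}.
\]
Its weak limit satisfies the Penrose condition.
\end{theorem}

\begin{remark}
Conversely, by Lemma~\ref{lem:damped}, every damped solution with $P(\mu_\infty)>0$ meets this criterion for suitable $\lambda_0,M,P_0$ and all large $T$. Translating time, we also see that $f_0=F(x-Tv,v)$ satisfies the assumptions of Theorem~\ref{theo:stab} (with a smaller radius) for $T$ large. Its distance in $L^2$ to the homogeneous states is $\|F-\Pi F\|_{L^2}$, which is arbitrary. For $\kappa=1$, one may take $F=(1+\cos x_1)\mu(v)$, with $\mu$ any Maxwellian.
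\end{remark}

\begin{theorem}\label{theo:CV}
Let $f$ be as in Theorem~\ref{theo:stab}, with in addition $f_0\in\G_{\lambda_0,m+2}$. Let $Z^0=f_0$ and $e_\tau=\tau^2+|\alpha-\frac12|\tau$. There exist $\tau_0,\lambda_1,C>0$ such that for all $\tau\le\tau_0$, $n\ge0$ and $k\ne0$,
\begin{align*}
\|S(-n\tau)(Z^n-f(n\tau))\|_{\lambda_1}&\le Ce_\tau,\\
|\widehat{E[Z^n]}(k)-\widehat E(n\tau,k)|&\le Ce_\tau e^{-\lambda_1|kn\tau|^\gamma}.
\end{align*}
In addition, $S(-n\tau)Z^n$ converges in $\G_{\lambda_1}$ as $n\to\infty$, and its limit is within $Ce_\tau$ of $g_\infty$.
\end{theorem}

\begin{remark}
When $f$ is a homogeneous equilibrium, Theorem~\ref{theo:stab} is known from the works cited above, and stronger forms of Theorem~\ref{theo:instab} go back to \cite{GS}. We do not use these results. The new point is that $f$ may be large and far from homogeneous.
\end{remark}

We borrow the decreasing Gevrey radius and the splitting into transport and reaction terms from \cite{MV,BMM}, and the formulation of the scheme as an equation with a piecewise constant time from \cite{FHR}. Two further points make the proof work. First, we let the top order norm grow like $\exp(t^{\gamma_1})$ with $\gamma_1<\gamma$. The decay of the field absorbs this loss, and the interaction with the large solution then falls under Gronwall's lemma. Second, an echo at frequency $k$ and time $t$ has strength $t/|k|^2$ in continuous time, but it can have strength $\tau t/|k|$ on the grid. If all echoes fell on the grid, the natural threshold would be $\gamma=1/2$. We show that few consecutive ones do. For this we use divided differences, as in classical bounds for integer points close to a curve \cite{Hux}.

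\subsection*{Organization of the paper}
Sections~\ref{sec:exact} and \ref{sec:num} contain preliminary estimates on the exact and numerical solutions. In Section~\ref{sec:CV}, we state the stability estimate and deduce Theorems~\ref{theo:stab}, \ref{theo:crit} and \ref{theo:CV}. Echoes are studied in Section~\ref{sec:echo}, and the stability estimate is proved in Section~\ref{sec:global}. Theorem~\ref{theo:instab} is proved in Section~\ref{sec:instab}, and Section~\ref{sec:concl} lists some open questions.

\subsection*{General notations}
\begin{itemize}
\item $\jb y=(1+|y|^2)^{1/2}$. Frequencies of the field lie in $\Z^d\setminus\{0\}$.
\item The constants $c,C$ and those implicit in $\lesssim$, $\approx$ never depend on $\tau$, on $\alpha$, or on time. All radii are at most $\lambda_0$.
\item We set $b=2^\gamma-1<1$, $b'=(1+b)/2$, and
\[
\sigma=\gamma-\tfrac13,\quad \delta=\tfrac{\sigma}{100},\quad\gamma_1=\gamma-\tfrac\sigma3,\quad\gamma_2=\gamma-\tfrac\sigma6 .
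\]
\end{itemize}

\section{Preliminary estimates: the exact solution}\label{sec:exact}

\subsection{Generalities}
The profile solves $\partial_tg=B_t(g,g)$, where
\[
B_\theta(u,w)=-E[S(\theta)u](x+\theta v)\cdot(\nabla_v-\theta\nabla_x)w .
\]
In Fourier variables,
\begin{equation}\label{eq:B}
\widehat{B_\theta(u,w)}(\xi)=-\kappa\sum_{l\ne0}\widehat u(l,l\theta)\frac{l\cdot(\eta-k\theta)}{|l|^2}\widehat w(\xi'),\qquad \xi'=\xi-(l,l\theta).
\end{equation}
Note that this vanishes at $\eta=k\theta$. Write $\omega=\omega_l=\jb{l,l\theta}$ and $\xi'=(k',\eta')$. Since $\eta-k\theta=\eta'-k'\theta$, we have for $\theta\ge0$
\begin{equation}\label{eq:elem}
|\eta-k\theta|\lesssim\jb\theta\jb{\xi'},\qquad\max(|l|,\theta)\le\omega\lesssim\jb\theta|l| .
\end{equation}
By concavity,
\begin{equation}\label{eq:sub}
\jb{\xi_1+\xi_2}^\gamma\le\jb{\xi_1}^\gamma+b\jb{\xi_2}^\gamma\quad\text{if }\jb{\xi_2}\le\jb{\xi_1}.
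\end{equation}
The Sobolev embedding on unit balls in $\eta$ gives, uniformly in $\lambda\in[0,\lambda_0]$,
\begin{equation}\label{eq:trace}
\sum_k\sup_\eta A_\lambda(\xi)^2\left(|\widehat u(\xi)|^2+|\nabla_\eta\widehat u(\xi)|^2\right)\lesssim\|u\|_\lambda^2 .
\end{equation}
In particular, $P$ is Lipschitz continuous for the norm $\|\cdot\|_\lambda$ if $\lambda>0$. The next two lemmas hold as well with a larger number of moments.

\begin{lemma}\label{lem:bil}
For $0\le\lambda<\lambda'$ and $j\in\{0,1,2\}$, there exist $c,C>0$, depending on the radii only through $\lambda_0$ and a lower bound for $\lambda'-\lambda$, such that
\[
\|\partial_\theta^jB_\theta(u,w)\|_\lambda\le Ce^{-c\theta^\gamma}\|u\|_{\lambda',m+j}\|w\|_{\lambda',m+j}.
\]
For $u,w\in\G_{\lambda'}$, the map $\theta\mapsto B_\theta(u,w)$ is continuous in $\G_\lambda$.
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:B} in $\theta$ and $\eta$. Use $A_\lambda(\xi)\lesssim A_\lambda(l,l\theta)A_\lambda(\xi')$, and bound $\widehat u$ and its derivatives by \eqref{eq:trace}. The gap between the radii absorbs all powers of $\omega$ and $\jb{\xi'}$, and leaves a factor $e^{-c\omega^\gamma}$. We sum in $l$ thanks to \eqref{eq:elem}. Continuity follows from the continuity of translations in $L^2$ and dominated convergence.
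\end{proof}

Denote by $(\cdot,\cdot)_\lambda$ the scalar product of $\G_\lambda$, and by $\|\cdot\|_{\lambda,*}$ the norm with weight $\jb\xi^{\gamma/2}A_\lambda$.

\begin{lemma}\label{lem:energy}
Let $0<\lambda\le\lambda_0/2$, $\rho_l=\widehat u(l,l\theta)$, and $U=\|e^{\lambda\omega_l^\gamma}\rho_l\|_{\ell^2_l}$. Then
\begin{align}
|(B_\theta(u,w),w)_\lambda|&\le C\jb\theta\Big(\sum_l\omega_le^{b\lambda\omega_l^\gamma}|\rho_l|\Big)\left(\lambda\|w\|_{\lambda,*}^2+\|w\|_\lambda^2\right)\notag\\
&\quad+C_\lambda\jb\theta^2U\|w\|_{b'\lambda}\|w\|_\lambda,\label{eq:en1}\\
\|B_\theta(u,w)\|_\lambda&\le C\jb\theta^2U\|w\|_{\lambda_0}.\label{eq:en2}
\end{align}
Here $C$ does not depend on $\lambda$, and $C_\lambda$ is bounded when $\lambda$ is bounded from below.
\end{lemma}

\begin{proof}
Write $A=A_\lambda$ and apply $\partial_\eta^\beta$ to \eqref{eq:B}. In the principal term all derivatives fall on $\widehat w$. In the other terms, one derivative removes the factor $\eta-k\theta$. The operator $B_\theta(u,\cdot)$ is a real divergence free vectorfield, hence it is skew-adjoint on $L^2$. In the principal term, we may therefore replace the weight $A(\xi)$ by $A(\xi)-A(\xi')$.

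If $\omega\le\jb{\xi'}$, then
\[
A(\xi)+\jb{\xi'}|A(\xi)-A(\xi')|\lesssim\omega e^{b\lambda\omega^\gamma}\left(1+\lambda\jb\xi^{\gamma/2}\jb{\xi'}^{\gamma/2}\right)A(\xi').
\]
This follows from \eqref{eq:sub} if $\omega\ge\jb{\xi'}/2$, and from \eqref{eq:sub} and the mean value theorem otherwise. With \eqref{eq:elem} and the Cauchy--Schwarz inequality, we get the first term in \eqref{eq:en1}. If $\omega>\jb{\xi'}$, then
\[
(A(\xi)+A(\xi'))\jb{\xi'}/|l|\lesssim\jb\theta e^{\lambda\omega^\gamma}A_{b\lambda}(\xi').
\]
Young's inequality in $k$ gives the second term, since
\[
\sum_{k'}\|A_{b\lambda}\partial_\eta^\beta\widehat w(k',\cdot)\|_{L^2}\le C_\lambda\|w\|_{b'\lambda}.
\]
The proof of \eqref{eq:en2} is like this last case, using $A(\xi)\lesssim A(l,l\theta)A(\xi')$.
\end{proof}

\subsection{Damped solutions}
The first term in \eqref{eq:en1} is proportional to $\lambda$. As for the Euler equations \cite{KV}, a large but integrable field thus divides the radius by a finite factor only. We will use
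\begin{equation}\label{eq:radius}
\lambda(t)=\frac{\lambda_0}2\exp\Big(-K\int_0^t\jb s^{-1-\delta}ds\Big),\qquad\lambda(\infty)>0 .
\end{equation}

\begin{lemma}\label{lem:damped}
Let $f$ be damped, with $f_0\in\G_{\lambda_0,m'}$, $m'\ge m$. There exist $\lambda>0$ and $g_\infty\in\G_{\lambda,m'}$ such that
\begin{equation}\label{eq:scat}
\|\partial_tg(t)\|_{\lambda,m'}+\|g(t)-g_\infty\|_{\lambda,m'}\lesssim e^{-ct^\gamma}.
\end{equation}
Conversely, a global solution whose profile is bounded in some $\G_\lambda$, $\lambda>0$, is damped.
\end{lemma}

\begin{proof}
Decreasing $\lambda_0$, we may assume that $|\widehat g(t,l,lt)|\lesssim e^{-\lambda_0\jb{l,lt}^\gamma}$. The coefficient of $\lambda\|g\|_{\lambda,*}^2$ in \eqref{eq:en1} is then at most $C_1\jb t^{-2}$, with $C_1$ independent of $K$. For $K=C_1$, this term is absorbed by $\lambda'(t)\|g\|^2_{\lambda(t),*}$, and
\[
\frac d{dt}\|g\|_{\lambda(t),m'}^2\lesssim\jb t^{-2}\|g\|^2_{\lambda(t),m'}.
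\]
To justify this computation, regard the field as given. The functions $v^\beta g$ solve a triangular linear transport system. The estimate applies to its Friedrichs approximations, and passes to the limit. So $g$ is bounded in $\G_{\lambda(\infty),m'}$, and \eqref{eq:scat} follows from Lemma~\ref{lem:bil}. The converse follows from \eqref{eq:trace}.
\end{proof}

From now on, whenever $f$ is damped, we decrease $\lambda_0$ so that \eqref{eq:scat} holds with $\lambda=\lambda_0$.

\section{Preliminary estimates: the numerical solution}\label{sec:num}

We allow any initial time $t_*\ge0$. Set $t_n=t_*+n\tau$ and $\theta_n=t_n+\alpha\tau$. On $[t_n,t_{n+1})$, define $\theta(t)=\theta_n$ and
\[
G(t)=S(-\theta_n)N(t-t_n)S(\alpha\tau)Z^n .
\]
By \eqref{eq:scheme}, $G$ is continuous, $G(t_n)=S(-t_n)Z^n$, and, as in \cite{FHR},
\begin{equation}\label{eq:clock}
\partial_tG=B_{\theta(t)}(G,G).
\end{equation}
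By \eqref{eq:B}, $\widehat G(t,k,k\theta_n)$ is constant on $[t_n,t_{n+1}]$.

\begin{lemma}[Consistency]\label{lem:cons}
Let $f$ be damped and $t_*=0$. Set
\[
w(t)=f_0+\int_0^tB_{\theta(s)}(g(s),g(s))ds,\qquad\eps_\tau=\sup_{t\ge0}\|w(t)-g(t)\|_{\lambda_0/2}.
\]
Then $\eps_\tau\to0$ as $\tau\to0$, and $\eps_\tau\lesssim e_\tau$ if \eqref{eq:scat} holds with $m'=m+2$. Moreover, $\widehat w(t,k,k\theta_n)$ is constant on $[t_n,t_{n+1}]$, and
\[
\int_0^\infty\|B_{\theta(t)}(w,w)-\partial_tw\|_{\lambda_0/4}dt\lesssim\eps_\tau .
\]
\end{lemma}

\begin{proof}
Let $\Psi(s,\theta)=B_\theta(g(s),g(s))$, so that
\[
w(t)-g(t)=\int_0^t\big(\Psi(s,\theta(s))-\Psi(s,s)\big)ds.
\]
Lemma~\ref{lem:bil} and dominated convergence give $\eps_\tau\to0$. With two more moments, the integrand equals $(\theta(s)-s)\partial_\theta\Psi(s,s)+O(\tau^2e^{-cs^\gamma})$ in $\G_{\lambda_0/2}$. The function $s\mapsto\partial_\theta\Psi(s,s)$ and its derivative are $O(e^{-cs^\gamma})$ in this space. Since $\theta(s)-s-(\alpha-\frac12)\tau$ has a primitive which is $O(\tau^2)$, an integration by parts yields $\eps_\tau\lesssim e_\tau$. The last two claims follow from \eqref{eq:B}, Lemma~\ref{lem:bil}, and
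\[
B_\theta(w,w)-\partial_tw=B_\theta(w-g,w)+B_\theta(g,w-g).\qedhere
\]
\end{proof}

\begin{lemma}[Discrete Penrose condition]\label{lem:penrose}
Let $\|\mu\|_{\lambda_0}\le M$ and $P(\mu)\ge P_0>0$. For $k\neq0$, set $\phi(t)=t\widehat\mu(kt)$. There exists $\tau_0>0$, depending only on $d,\gamma,m,\lambda_0,M,P_0$, such that for $\tau\le\tau_0$ and any finite sequence $(u_n)_{0\le n\le N}$,
\[
\sum_{n\le N}|u_n|^2\le\frac4{P_0^2}\sum_{n\le N}\Big|u_n+\kappa\tau\sum_{j<n}\phi((n-j)\tau)u_j\Big|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:trace}, $|\phi|+|\phi'|\lesssim e^{-ct^\gamma}$ uniformly in $k$. The function
\[
D^\tau(z)=1+\kappa\tau\sum_{j\ge1}\phi(j\tau)e^{-zj\tau}
\]
has period $2i\pi/\tau$. Let $\operatorname{Re}z\ge0$ and $|\operatorname{Im}z|\le\pi/\tau$. If $|z|\le\tau^{-1/2}$, the error in the Riemann sum is $|D^\tau-D_k|\lesssim\tau\jb z\lesssim\tau^{1/2}$. If $|z|\ge\tau^{-1/2}$, integration and summation by parts give
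\[
|D_k-1|+|D^\tau-1|\lesssim|z|^{-1}+\tau|1-e^{-z\tau}|^{-1}\lesssim\tau^{1/2}.
\]
Hence $|D^\tau|\ge P_0/2$ on $\operatorname{Re}z\ge0$ for $\tau$ small. So $1/D^\tau$ is a bounded holomorphic function of $e^{-z\tau}$ on the unit disc. It defines a causal inverse on $\ell^2$, with norm at most $2/P_0$.
\end{proof}

\section{Convergence}\label{sec:CV}

The following estimate is proved in Section~\ref{sec:global}.

\begin{proposition}\label{prop:global}
Given $\lambda_0,M,P_0>0$, there exist $\tau_0,\eps_1,\lambda_1,C>0$, independent of $t_*$, with the following property. Let $\tau\le\tau_0$, $\eps\le\eps_1$, and let $w:[t_*,\infty)\to\G_{\lambda_0}$ be continuous and piecewise $C^1$. Assume that:
\begin{itemize}
\item $\|w(t)\|_{\lambda_0}\le M$, and $\widehat w(t,k,k\theta_n)$ is constant on each $[t_n,t_{n+1}]$;
\item $\|\Pi w(t)-\mu\|_{\lambda_0}\le\eps+M\jb t^{-1}$, where $\|\mu\|_{\lambda_0}\le M$ and $P(\mu)\ge P_0$;
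\item the residual $\mathcal R=B_{\theta(t)}(w,w)-\partial_tw$ and the initial error satisfy
\[
\|G(t_*)-w(t_*)\|_{\lambda_0}+\int_{t_*}^\infty\|\mathcal R(t)\|_{\lambda_0}dt\le\eps .
\]
\end{itemize}
Then the solution to \eqref{eq:clock} satisfies $\sup_{t\ge t_*}\|G(t)-w(t)\|_{\lambda_1}\le C\eps$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{theo:CV}]
Take $w$ from Lemma~\ref{lem:cons}, $\mu=\mu_\infty$, and $Z^0=f_0'$. Proposition~\ref{prop:global}, with radius $\lambda_0/4$, gives
\begin{equation}\label{eq:main}
\sup_{t\ge0}\|G(t)-g(t)\|_{\lambda_1}\lesssim\eps_\tau+\|f_0'-f_0\|_{\lambda_0},
\end{equation}
provided that $\tau$ and the right hand side are small. With $f_0'=f_0$, this is the first estimate. The second one follows from \eqref{eq:trace} at $\eta=kn\tau$. By Lemma~\ref{lem:bil}, $\|\partial_tG\|_{\lambda_1/2}\lesssim e^{-ct^\gamma}$. The last statement follows, after replacing $\lambda_1$ with $\lambda_1/2$.
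\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:stab}]
The estimate \eqref{eq:main} requires no extra moments, and $\eps_\tau\to0$. By \eqref{eq:trace} and Lemma~\ref{lem:bil}, the functions $\widehat G(t,k,\eta)$ are equicontinuous in $(t,\eta)$, and are $O(e^{-\lambda_1\jb\xi^\gamma})$ uniformly in $\tau$. Along a sequence $\tau\to0$, they converge locally uniformly to some $\widehat{g'}$. Dominated convergence in the integral form of \eqref{eq:clock} and \eqref{eq:B} gives $\partial_tg'=B_t(g',g')$ and $g'(0)=f_0'$. The estimate of the theorem follows from \eqref{eq:main} by weak lower semicontinuity. Then $f'$ is damped by Lemma~\ref{lem:damped}. Its limit satisfies the Penrose condition for $\eps_1$ small, by continuity of $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:crit}]
Take $t_*=T$, $G(T)=F$, $w\equiv F$ and $\mu=\Pi F$. By Lemma~\ref{lem:bil}, the residual $B_{\theta(t)}(F,F)$ has norm $O(e^{-cT^\gamma})$ in $L^1([T,\infty);\G_{\lambda_0/2})$. Apply Proposition~\ref{prop:global} with radius $\lambda_0/2$, and let $\tau\to0$ as above.
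\end{proof}

\section{Discrete echoes}\label{sec:echo}

A \emph{step} $e$ goes from a point $(l,s)$ to a point $(k,t)$, where $k,l\ne0$, and $s<t$ belong to the grid $\{\theta_n\}$. A \emph{chain} is a finite sequence of steps, each starting where the previous one ends. Given $c_0,C_0>0$, define
\begin{gather*}
\jb e=\jb{k-l,kt-ls},\qquad L(e)=(t-s)\jb t^{-1-\delta}|ls|^\gamma,\\
\mathcal K(e)=C_0\tau(t-s)\exp\left(-c_0\jb e^\gamma-c_0L(e)\right).
\end{gather*}
We will often use the identity
\begin{equation}\label{eq:id}
k(t-s)=(kt-ls)+(l-k)s .
\end{equation}

\begin{proposition}\label{prop:echo}
There exist $K_0,T_0,C$, depending only on $d,\gamma,c_0,C_0$, with the following property. If $r,F$ are nonnegative square summable functions of $(k,t)$, $t\le\theta_N$, such that
\[
r(k,t)\le F(k,t)+\mathbf 1_{|k|>K_0}\sum_{l}\sum_{T_0\le s<t}\mathcal K(e)r(l,s),
\]
then $\|r\|_{\ell^2}\le C\exp(\theta_N^{\gamma_1})\|F\|_{\ell^2}$.
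\end{proposition}

We first factorize $\mathcal K=Q\Gamma$, with
\[
Q(e)=c_1\tau\left(\tau+|k|^{-1}\right)^{-1}\exp\left(-c_0\jb e^\gamma/2\right).
\]
The sum of $\tau e^{-c|kt-ls|^\gamma}$ over $s$ is $O(\tau+|l|^{-1})$, and its sum over $t$ is $O(\tau+|k|^{-1})$. Since $|k|\lesssim\jb{k-l}|l|$, Schur's test shows that $Q$ has norm at most $1/2$ on $\ell^2$ if $c_1$ is small. We fix such a $c_1$.

Define the \emph{cost} of a step by $\mathfrak c(e)=c_0(\jb e^\gamma+L(e))/5$. By \eqref{eq:id}, for $s\ge1$,
\begin{equation}\label{eq:Gamma}
\Gamma(e)\le C_1\frac t{|k|}\Big(\tau+\frac1{|k|}\Big)e^{-2\mathfrak c(e)},\qquad
\Gamma(e)\le\frac{C_1}{|k|}e^{-2\mathfrak c(e)}\quad\text{if }l=k .
\end{equation}
We take $K_0=C_1$, and only consider steps with $|k|>K_0$.

Let $T\le s<t\le2T$, with $T$ large, and set $R=T^\delta$. We say that a step is \emph{short} if $\jb e\le R$. It is \emph{critical} if it is short and
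\[
R^2T^{1/2}<|k|\le\tau RT .
\]
We claim that
\begin{equation}\label{eq:dicho}
\Gamma(e)\le Te^{-\mathfrak c(e)}\ \text{ if $e$ is critical},\qquad\Gamma(e)\le e^{-\mathfrak c(e)}\ \text{ otherwise.}
\end{equation}
This is clear from \eqref{eq:Gamma} if $e$ is critical, if $l=k$, or if $e$ is not short. Suppose that $e$ is short, $l\ne k$ and $|k|\le R^2T^{1/2}$. Then $|k|(t-s)\ge T/2$ by \eqref{eq:id}, and $|ls|\ge|k|T/2$. Therefore
\[
L(e)\gtrsim T^{\gamma-\delta}|k|^{\gamma-1}\ge T^{3\sigma/2-3\delta},
\]
and \eqref{eq:dicho} follows. In the remaining case, $|k|$ exceeds both $R^2T^{1/2}$ and $\tau RT$, so the first prefactor in \eqref{eq:Gamma} is $O(1/R)$.

The next lemma shows that the gains from many critical steps are always offset by the cost.

\begin{lemma}\label{lem:arith}
Let $\nu=\lceil T^{1/3+\sigma/2}\rceil$. For $T$ sufficiently large, independently of $\tau$ and $\theta_0$, every chain with times in $[T,2T]$ which contains $\nu$ critical steps has total cost at least $\nu\log T$.
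\end{lemma}

\begin{proof}
Let $(k_i,s_i)_{0\le i\le I}$ be the points of the chain and $e_1,\dots,e_I$ its steps. Suppose that the total cost is less than $\nu\log T$.

\emph{Reduction to one dimension.} Since $1/3+\sigma/2<\gamma<1$,
\[
\sum\jb{e_i}\le\Big(\sum\jb{e_i}^\gamma\Big)^{1/\gamma}\lesssim(\nu\log T)^{1/\gamma}=o(T).
\]
Thus $k_is_i=\eta+o(T)$ for all $i$, where $\eta=k_0s_0$. Let $p=|\eta|/T$. As one step is critical,
\begin{equation}\label{eq:p}
R^2T^{1/2}\lesssim p\lesssim\tau RT,\quad\text{hence}\quad\tau p\gtrsim R^3,\quad\tau^{-1}\lesssim RT/p .
\end{equation}
Choose a coordinate and a sign for which the component $y$ of $\eta$ is at least $|\eta|/\sqrt d$. Let $p_i\in\Z$ be the same component of $k_i$. Then $|p_i-y/s_i|\le1/4$, so $p_i\approx p$ and $(p_i)$ is nonincreasing. If $e_i$ is short, \eqref{eq:id} gives
\[
(p_{i-1}-p_i)s_{i-1}\ge\tau p_i-R>0,
\]
so $1\le p_{i-1}-p_i\le R$. Finally, $L(e_i)\gtrsim(s_i-s_{i-1})T^{-1-\delta}(pT)^\gamma$. The bound on the cost and $\log T\lesssim R$ then imply
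\begin{equation}\label{eq:V}
V:=p_0-p_I\lesssim1+p\frac{s_I-s_0}T\lesssim1+\nu R^2p(pT)^{-\gamma}.
\end{equation}

\emph{Counting.} The number of steps which are not short is $O(\nu R^{-\gamma}\log T)=o(\nu)$. So for $q\in\{1,2\}$, there are at least $\nu/2$ indices $i$ such that $e_{i+1},\dots,e_{i+q}$ are short. The corresponding integers $p_i$ are distinct. For such an $i$, set $a_j=p_i-p_{i+j}$. Then
\[
0=a_0<\dots<a_q\le2R,\qquad D:=\prod_{j<j'}(a_{j'}-a_j)\le2R^3 .
\]
Consider the divided difference
\[
[u]=\sum_{j=0}^q\frac{u_j}{\prod_{j'\ne j}(p_{i+j}-p_{i+j'})}.
\]
It vanishes on constants, and its denominators are integers which divide $D$. Hence it maps $(s_{i+j})_j$ into $(\tau/D)\Z$. It maps $(1/p_{i+j})_j$ to $(-1)^q/\prod_jp_{i+j}$. Since $s_{i+j}=p_is_i/p_{i+j}+O(R/p)$ and $p_is_i=y+O(T)$, we obtain
\begin{equation}\label{eq:near}
\operatorname{dist}\Big(\Phi(p_i),\frac\tau D\Z\Big)\lesssim\frac Rp+\frac T{p^{q+1}},\qquad\Phi(x):=\frac y{\prod_{j=0}^q(x-a_j)} .
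\end{equation}
On $[p_I,p_0]$, we have $\Phi\approx T/p^q$ and $-\Phi'\approx T/p^{q+1}$. For given $(a_j)$, the multiple of $\tau/D$ nearest to $\Phi(p_i)$ therefore takes $O(1+VTD/(\tau p^{q+1}))$ values. By \eqref{eq:near}, each value corresponds to $O(1+Rp^q/T)$ integers $p_i$. There are $O(R^2)$ choices for $(a_j)$, so
\begin{equation}\label{eq:count}
\nu\lesssim R^6\Big(1+\frac{VT}{\tau p^{q+1}}\Big)\Big(1+\frac{p^q}T\Big).
\end{equation}

\emph{The case $p\ge T^{3/4}$.} Take $q=1$. By \eqref{eq:p} and \eqref{eq:V}, we have $1+p/T\lesssim R$ and
\[
\frac{VT}{\tau p^2}\lesssim\frac{RT^2}{p^3}+\nu R^3\frac{T^2}{p^2}(pT)^{-\gamma}\lesssim1+\nu R^3T^{-1/12}.
\]
Thus $\nu\lesssim R^7+\nu R^{10}T^{-1/12}$. This is absurd for large $T$, since $10\delta<1/15$.

\emph{The case $p\le T^{3/4}$.} Take $q=2$. Now $\Phi(p_i)\approx T/p^2$ is much larger than the right hand side of \eqref{eq:near}. The nearest multiple of $\tau/D$ is therefore not zero, and $\tau\lesssim R^3T/p^2$. With \eqref{eq:p}, this gives $p^3\lesssim R^4T^2$, hence $1\lesssim p^2/T\lesssim R^3T^{1/3}$. Moreover,
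\[
\frac V{\tau p}\lesssim1+\nu R^3\frac Tp(pT)^{-\gamma}\lesssim1+\nu R^3T^{-3\sigma/2}.
\]
Then \eqref{eq:count} yields $\nu\lesssim R^9T^{1/3}+\nu R^9T^{-3\sigma/2}$. This is absurd, since $9\delta<\sigma/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:echo}]
Take $T_0$ such that \eqref{eq:dicho} and Lemma~\ref{lem:arith} hold for $T\ge T_0$. Cut a chain with times in $[T,2T]$ into pieces containing exactly $\nu$ critical steps, and a last piece containing fewer. The product of $\Gamma$ is at most $1$ on each complete piece, and at most $T^\nu$ on the last one.

A chain with times in $[T_0,t]$ splits into $O(\log t)$ such dyadic chains, joined by $O(\log t)$ steps on which $\Gamma\lesssim t$. Since $\gamma_1>1/3+\sigma/2$, the product of $\Gamma$ along it is at most $C\exp(t^{\gamma_1})$. Let $W(k,t)$ be the supremum of these products over the chains ending at $(k,t)$, including the empty chain. Then
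\[
1\le W(k,t)\le C\exp(t^{\gamma_1}),\qquad W(k,t)\ge\Gamma(e)W(l,s)
\]
for every step occurring in the assumed inequality. Dividing that inequality by $W$, we get $r/W\le F+Q(r/W)$. Hence $\|r/W\|_{\ell^2}\le2\|F\|_{\ell^2}$.
\end{proof}

\section{Global stability}\label{sec:global}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
The error $h=G-w$ solves
\begin{equation}\label{eq:h}
\partial_th=B_\theta(G,h)+B_\theta(h,w)+\mathcal R,\qquad\theta=\theta(t).
\end{equation}
Let $\lambda(t)$ be given by \eqref{eq:radius}. The quantity $\rho^n_k=\widehat h(t,k,k\theta_n)$ does not depend on $t\in[t_n,t_{n+1}]$. We set
\[
\Omega_k^n=e^{\lambda(t_n)\jb{k,k\theta_n}^\gamma},\qquad u_k^n=\Omega^n_k\rho_k^n,\qquad H(t)=\sup_{t_*\le s\le t}\|h(s)\|_{\lambda(s)}.
\]
By \eqref{eq:trace}, $\|u^n\|_{\ell^2}\lesssim H(t_n)$. We work on an interval $[t_*,t^*]$ on which
\begin{equation}\label{eq:boot}
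\|h(t)\|_{b'\lambda(t)}\le\eps_0,
\end{equation}
where $\eps\le\eps_0\le1$. The constants are chosen in the following order: $K$, then $K_0$ and $T_0$, then a time $T_1\ge T_0$, then $\eps_0$, and finally $\eps_1$.

\smallskip
\emph{Step 1: the energy estimate.} Apply \eqref{eq:en1} to $B_\theta(G,h)$, with $G=w+h$. By \eqref{eq:trace} and \eqref{eq:boot}, the coefficient of $\lambda\|h\|^2_{\lambda,*}$ is at most $(C_2+C_K\eps_0)\jb t^{-2}$, where $C_2$ does not depend on $K$. We take $K=C_2+1$ and require $C_K\eps_0\le1$. This term is then absorbed by $\lambda'(t)\|h\|_{\lambda(t),*}^2$.

In the last term of \eqref{eq:en1}, we have $U\lesssim e^{-ct^\gamma}+\|u^n\|_{\ell^2}$ and $\|h\|_{b'\lambda}\le\min(1,\|h\|_\lambda)$. Using \eqref{eq:en2} for $B_\theta(h,w)$, we get on $[t_n,t_{n+1}]$
\[
\frac d{dt}\|h\|_{\lambda(t)}\lesssim\jb t^{-2}\|h\|_{\lambda(t)}+\jb t^2\|u^n\|_{\ell^2}+\|\mathcal R\|_{\lambda_0}.
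\]
Therefore
\begin{equation}\label{eq:H}
H(t)\lesssim\eps+\jb t^2\tau\sum_{t_n\le t}\|u^n\|_{\ell^2}.
\end{equation}

Let us justify this computation. Suppose that $H(t_n)<\infty$ and that \eqref{eq:boot} holds at $t_n$. Then $\rho^n$ is known, and \eqref{eq:h} is a linear transport equation on $[t_n,t_{n+1}]$. Using only $\|\cdot\|_{b'\lambda}\le\|\cdot\|_\lambda$, the same computation bounds its Friedrichs approximations in $\G_{\lambda(t)}$ on this whole interval. They therefore converge in $\G_{b'\lambda(t)}$, and the integrated estimate passes to the limit. In addition, $H(t_{n+1})<\infty$, and the left hand side of \eqref{eq:boot} is continuous on $[t_n,t_{n+1}]$.

\smallskip
\emph{Step 2: the equation for the density.} Set
\[
a(s)=\exp(-s^{\gamma_2}),\qquad Y(t)=\eps+\int_{t_*}^ta(s)H(s)ds .
\]
We call a contribution to $u^n$ \emph{harmless} if its norm in $\ell^2_k$ is $O(Y(t_n))$. Write
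\[
\partial_th=B_\theta(w,h)+B_\theta(h,h)+B_\theta(h,w)+\mathcal R.
\]
Integrate over $[t_*,t_n]$, take the Fourier transform at $(k,k\theta_n)$, and multiply by $\Omega_k^n$. The contributions of $h(t_*)$ and $\mathcal R$ are harmless by \eqref{eq:trace}. For $s\in[t_j,t_{j+1}]$, the notation of \eqref{eq:B} becomes
\[
\omega=\jb{l,l\theta_j},\qquad\xi'=(k-l,k\theta_n-l\theta_j).
\]

Consider first $B_\theta(w,h)$, and the part of $B_\theta(h,h)$ where $\omega\le\jb{\xi'}$. We have $\lambda(t_n)\le\lambda(s)$ and $|k|(\theta_n-\theta_j)\lesssim\jb s\jb{\xi'}$. By \eqref{eq:sub}, \eqref{eq:trace} and \eqref{eq:boot}, the weighted integrand is bounded by
\[
C\jb s\sum_le^{-c\omega^\gamma}A_{\lambda(s)}(\xi')|\widehat h(s,\xi')| .
\]
Its norm in $\ell^2_k$ is $O(e^{-cs^\gamma}H(s))$, so these terms are harmless. Up to harmless terms, we are left with
\begin{equation}\label{eq:react}
u^n_k=-\kappa\tau\sum_{j<n}\sum_l(\theta_n-\theta_j)\frac{k\cdot l}{|l|^2}\frac{\Omega_k^n}{\Omega_l^j}X^j(\xi')u_l^j ,
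\end{equation}
where $X^j(\xi')$ is the average of $(\widehat w+\mathbf 1_{\jb{\xi'}<\omega}\widehat h)(s,\xi')$ over $s\in[t_j,t_{j+1}]$.

By \eqref{eq:sub}, \eqref{eq:trace} and \eqref{eq:boot},
\[
\frac{\Omega_k^n}{\Omega_l^j}|X^j(\xi')|\lesssim e^{-c\jb{\xi'}^\gamma}e^{-(\lambda(t_j)-\lambda(t_n))\omega^\gamma}.
\]
Moreover $\lambda(t_j)-\lambda(t_n)\gtrsim(\theta_n-\theta_j)\jb{\theta_n}^{-1-\delta}$ and $|k|/|l|\lesssim\jb{\xi'}$. Each term in \eqref{eq:react} is thus bounded by $\mathcal K(e)|u_l^j|$, where $e$ goes from $(l,\theta_j)$ to $(k,\theta_n)$. The constants $c_0,C_0$ do not depend on $\eps_0$. Let $K_0,T_0$ be given by Proposition~\ref{prop:echo}, and let $T_1\ge T_0$.

Two more parts of \eqref{eq:react} are harmless, because they satisfy
\[
\mathcal K(e)\lesssim\tau a(\theta_j)e^{-c|k-l|^\gamma}.
\]
The first one is the part where $\theta_j<T_1$. The bound then follows from \eqref{eq:id}, with a constant depending on $T_1$. The second one is the part where $\theta_j\ge T_1$, $|k|\le K_0$ and $l\ne k$. There, by \eqref{eq:id}, either $\jb e\ge\theta_j/2$, or $\theta_j/(2K_0)\le\theta_n-\theta_j\lesssim\theta_j^2$. In the latter case $L(e)\gtrsim\theta_j^{\gamma-2\delta}$, and $\gamma-2\delta>\gamma_2$.

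\smallskip
\emph{Step 3: low frequencies.} Let $|k|\le K_0$. Only the terms with $l=k$ and $\theta_j\ge T_1$ remain. Write $\zeta=k(\theta_n-\theta_j)$. Differentiating $t\mapsto\lambda(t)\jb{k,k(t+\alpha\tau)}^\gamma$, and using \eqref{eq:sub}, we find
\[
|\log(\Omega_k^n/\Omega^j_k)|\lesssim T_1^{\gamma-1}(\theta_n-\theta_j),\qquad\Omega_k^n/\Omega_k^j\le e^{\lambda_0\jb\zeta^\gamma/2}.
\]
Together with \eqref{eq:boot} and the assumption on $\Pi w-\mu$, this yields
\[
\Big|\frac{\Omega_k^n}{\Omega_k^j}X^j(0,\zeta)-\widehat\mu(\zeta)\Big|\le C\left(\eps_0+T_1^{\gamma-1}\right)e^{-c(\theta_n-\theta_j)^\gamma},
\]
where $c,C$ do not depend on $T_1$ or $\eps_0$.

We move the convolution with $t\widehat\mu(kt)$ to the left hand side of \eqref{eq:react}, for all $j<n$. The terms added for $\theta_j<T_1$ are harmless. Apply Lemma~\ref{lem:penrose} and Young's inequality. For $T_1$ large and $\eps_0$ small, the error above is absorbed, and for $t_N\le t^*$,
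\[
\tau\sum_{n\le N}\sum_{|k|\le K_0}|u_k^n|^2\lesssim\jb{t_N}Y(t_N)^2 .
\]

\smallskip
\emph{Step 4: conclusion.} Apply Proposition~\ref{prop:echo} to $r=|u|$. We take $F=|u|$ for $|k|\le K_0$, and $F$ equal to the modulus of the harmless terms for $|k|>K_0$. This gives
\[
\Big(\tau\sum_{n\le N}\|u^n\|^2_{\ell^2}\Big)^{1/2}\lesssim\jb{t_N}^{1/2}\exp(t_N^{\gamma_1})Y(t_N).
\]
By \eqref{eq:H}, $H(t)\lesssim\jb t^3\exp(t^{\gamma_1})Y(t)$. Since $\gamma_2>\gamma_1$, the function $a(t)\jb t^3\exp(t^{\gamma_1})$ is integrable. Gronwall's lemma gives $Y\lesssim\eps$, hence
\[
H(t)\lesssim\eps\jb t^3\exp(t^{\gamma_1}).
\]
Finally, apply Lemma~\ref{lem:bil} to \eqref{eq:h}, with radii $b'\lambda(t)<\lambda(t)$:
\[
\|\partial_th\|_{b'\lambda(t)}\lesssim e^{-ct^\gamma}\left(H+H^2\right)+\|\mathcal R\|_{\lambda_0}.
\]
As $\lambda$ decreases and $\gamma_1<\gamma$, integration yields $\|h(t)\|_{b'\lambda(t)}\le C\eps$ on $[t_*,t^*]$, where $C$ does not depend on $t_*$, $t^*$ or $\tau$. If $C\eps_1\le\eps_0/2$, this improves \eqref{eq:boot}, which therefore holds for all time. The proposition follows, with $\lambda_1=b'\lambda(\infty)$.
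\end{proof}

\section{Instability}\label{sec:instab}

\begin{proof}[Proof of Theorem~\ref{theo:instab}]
Write $\mu=\mu_\infty$. The functions $D_k$ are holomorphic for $\operatorname{Re}z>0$, and tend to $1$ there as $|k|+|z|\to\infty$. We can thus choose $\varrho\in(0,\operatorname{Re}z_0)$ such that $|D_k(z)|\ge c$ for all $k\ne0$ and $\operatorname{Re}z=\varrho$. For $T\ge1$, set
\[
\|r\|_{(T)}^2=\int_T^\infty e^{-2\varrho(t-T)}\sum_{k\ne0}|r_k(t)|^2dt .
\]

\emph{A constraint on solutions which stay close to $f$.} Let $g'=g+h$ be the profile of a global solution, with $|h(t)|_{d+3}\le\delta_0\le1$ for all $t$. Let $\rho_k(t)=\widehat h(t,k,kt)$, so that $\|\rho\|_{(T)}<\infty$. We have $\partial_th=B_t(g,h)+B_t(h,g')$, hence for $t\ge T$,
\begin{equation}\label{eq:volt}
\rho_k(t)+\kappa\int_T^t(t-s)\widehat\mu(k(t-s))\rho_k(s)ds=\widehat h(T,k,kt)+I_k(t)+I'_k(t).
\end{equation}
Here $I$ and $I'$ are the integrals over $s\in[T,t]$ of the Fourier transforms, at $(k,kt)$, of $B_s(g,h)$ and $B_s(h,g'-\mu)$ respectively.

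Recall that $\|\cdot\|_0=|\cdot|_1$. We use the classical $H^1$ estimate for the transport term $B_t(g,h)$, and argue as for \eqref{eq:en2} for $B_t(h,g')$. This gives
\[
\|h(s)\|_0\lesssim\|h(T)\|_0+\jb s^2\int_T^s\|\rho\|_{\ell^2}\lesssim\|h(T)\|_0+\jb s^2e^{\varrho(s-T)}\|\rho\|_{(T)}.
\]
By \eqref{eq:elem} and \eqref{eq:trace}, $\|I(t)\|_{\ell^2}\lesssim\int_T^te^{-cs^\gamma}\|h(s)\|_0ds$. Therefore
\[
\|I\|_{(T)}\lesssim T^{-2}\left(\|h(T)\|_0+\|\rho\|_{(T)}\right).
\]

In $I'$, write $g'-\mu=h+(g-g_\infty)+(g_\infty-\mu)$. By Young's inequality, the first two terms contribute $O(\delta_0+e^{-cT^\gamma})\|\rho\|_{(T)}$. After conjugation by the weight, the third one has a kernel bounded by
\[
C\mathbf 1_{l\ne k}(t-s)e^{-\varrho(t-s)}e^{-c\jb{k-l,kt-ls}^\gamma}.
\]
On $|k|\ge T^{1/2}$, its integrals in $s$ and in $t$ are $O(T^{-1/2}e^{-c'|k-l|^\gamma})$. On $|k|\le T^{1/2}$, \eqref{eq:id} shows that either $|kt-ls|\ge T/2$ or $t-s\ge T^{1/2}/2$. The kernel is then $O(T^{-1}e^{-\varrho(t-s)/2}e^{-c'|k-l|^\gamma})$. By Schur's test,
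\[
\|I'\|_{(T)}\lesssim(\delta_0+T^{-1/2})\|\rho\|_{(T)}.
\]

Introduce
\[
\mathcal N(\psi)=\|\widehat\psi(k,kt)\|_{(T)}+T^{-1}\|\psi\|_0,\qquad
\ell(\psi)=\int_T^\infty e^{-z_0(t-T)}\widehat\psi(k_0,k_0t)dt .
\]
Apply Plancherel's formula to \eqref{eq:volt} on the line $\operatorname{Re}z=\varrho$. For $T$ large and $\delta_0$ small, we get $\|\rho\|_{(T)}\lesssim\mathcal N(h(T))$. Now take the Laplace transform of \eqref{eq:volt} at $(k_0,z_0)$. The left hand side vanishes. Since $\operatorname{Re}z_0>\varrho$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cone}
|\ell(h(T))|\le C(\delta_0+T^{-1/2})\mathcal N(h(T)),
\end{equation}
with $C$ independent of $T$ and $\delta_0$.

\emph{Data which violate the constraint.} Choose a real Schwartz function $\chi$ such that $\int_0^\infty e^{-z_0t}\widehat\chi(k_0t)dt\ne0$, and let $\psi=\cos(k_0\cdot(x+Tv))\chi(v)$. Then $\ell(\psi)$ is a nonzero constant and $\mathcal N(\psi)\lesssim1$, uniformly in $T$. Fix $T$ large and $\delta_0$ small, so that $\psi$ violates \eqref{eq:cone}. The functions which violate \eqref{eq:cone} form an open cone $\mathcal C$ for the norm $\|\cdot\|_0$.

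The linearized equation $\partial_th=B_t(g,h)+B_t(h,g)$ is a transport equation with a bounded perturbation. Its flow $\mathcal U(t)$ is an isomorphism for each norm $|\cdot|_N$, $N\ge1$. Since $\G_{\lambda_0}$ is dense for $\|\cdot\|_0$ (for any value of $\lambda_0$), there is $\varphi\in\G_{\lambda_0}$ with $\mathcal U(T)\varphi\in\mathcal C$.

Suppose that $f^\eps$ satisfies the bound in the theorem, and let $h^\eps=g^\eps-g$. On $[0,T]$, the $H^1$ estimate gives $\|h^\eps\|_0=O(\eps)$. The function $q=h^\eps/\eps-\mathcal U\varphi$ solves
\[
\partial_tq=B_t(g^\eps,q)+B_t(q,g)+B_t(h^\eps,\mathcal U\varphi),\qquad q(0)=0,
\]
so the same estimate gives $\|q(T)\|_0=O(\eps)$. Thus $h^\eps(T)\in\mathcal C$ for small $\eps$, which contradicts \eqref{eq:cone}.
\end{proof}

\section{Conclusion and outlooks}\label{sec:concl}

We have shown that the stability of a damped solution is governed by the dispersion relation of its weak limit, whatever its size and whatever happens on bounded time intervals. In the stable case, splitting methods inherit this stability and converge uniformly in time. The marginal case, where some $D_k$ vanishes on the imaginary axis and none vanishes to its right, is not covered by our results.

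The strict inequality $\gamma>1/3$ is what allows echoes of any amplitude to be absorbed at large times. For $\gamma=1/3$, the radius competes with the amplitude (see \cite{Luo}), and we expect that an analogue of Theorem~\ref{theo:stab} would require a condition relating the two.

Finally, Theorem~\ref{theo:CV} concerns the discretization in time only. A velocity grid causes recurrence, so a fully discrete version would need some filtering. Combined with explicit constants in Theorem~\ref{theo:crit}, it could lead to a computer-assisted proof of Landau damping for given large data.

\end{document}
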